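\documentclass[11pt]{article}
\usepackage[textwidth=5.5in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{plain}[theorem]{}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Cohomology modulo $n$ and products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

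\begin{abstract}
The Tate conjecture predicts that the cohomology of a smooth projective variety over a finite field can be obtained from products of curves by algebraic correspondences. We prove a form of this prediction with finite coefficients prime to the characteristic. The whole cohomology ring modulo $n$ of any such variety is pulled back, by a single rational map, from the quotient of a power of a Fermat curve by a finite group, and the pullback has a multiplicative Galois-equivariant section. With other Kummer covers of the line in place of Fermat curves, the theorem holds over every perfect field. This includes $\mathbb{C}$, where the statement with rational coefficients is false.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivating examples}

Milne and Ramachandran \cite{MR} conjecture a formula for the special values of the zeta function of any motivic complex over a finite field. Their evidence depends either on the Tate conjecture or on a theory of rational Tate classes founded on abelian varieties. They expect the category of motivic complexes not to grow when other varieties are added to the abelian varieties (\cite{MR}, \S 8).

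The Tate conjecture for abelian varieties over finite fields has now been obtained by combining the preprint \cite{OAI} with earlier work of Milne; see \cite{M26}. What remains is therefore a geometric assertion.
\begin{quote}
(A) The $\Q_\ell$-cohomology of every smooth projective variety over $\bar\F_p$ is spanned by the images of algebraic correspondences from products of curves.
\end{quote}
Indeed, Frobenius acts semisimply on the cohomology of a product of curves. Granted (A), every Tate class is thus a sum of images of Tate classes on such products, and these are algebraic. Conversely, the full Tate conjecture implies (A) (\cite{M94}, \S 2).

The model case is a Fermat hypersurface, which is dominated by a product of Fermat curves \cite{SK}. Grothendieck once hoped that every variety is dominated by a product of curves, and Serre answered with a counterexample (see \cite{Sch}). Over $\mathbb{C}$ even the analogue of (A) fails, for example, for very general surfaces of large degree in $\mathbb{P}^3$ (\cite{D72}, \S 7; \cite{Sch}).

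With finite coefficients there is a positive result of a birational nature. Bogomolov and Tschinkel \cite{BT} show that the \emph{unramified} cohomology classes of a function field over $\bar\F_p$ are induced from open subsets of quotients of products of projective spaces by finite abelian groups. This suggests allowing finite quotients, and asking for all the cohomology of the variety itself.

\subsection{Statement of the theorem}

Let $k$ be a perfect field. A projective variety $W$ over $k$ is a \emph{product-quotient} if $W_{\bar k}\simeq C^m/\Delta$, with $C$ a smooth projective curve and $\Delta$ a finite group of automorphisms of $C^m$. It is a \emph{Fermat quotient} if $C$ can be taken to be the Fermat curve of some degree $N$ invertible in $k$, and $\Delta$ to be a subgroup of $(\mu_N^2)^m\rtimes S_m$.

Fix an integer $n$ invertible in $k$, and put $\Lambda=\Z/n\Z$. For a variety $X$ over $k$, we regard $R\Gamma(\bar X,\Lambda)$ as an object of $\mathsf{D}^b_c(k,\Lambda)$. It is the realization modulo $n$ of the motivic complex of $X$.

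\begin{theorem}\label{main}
Let $X$ be a projective variety over $k$. There exist a product-quotient $W$ over $k$, morphisms of projective varieties
\[
X\xleftarrow{\ \pi\ }X'\xrightarrow{\ f\ }W
\]
with $\pi$ birational, and a morphism
\[
s\colon R\Gamma(\bar X,\Lambda)\longrightarrow R\Gamma(\bar W,\Lambda)
\]
in $\mathsf{D}^b_c(k,\Lambda)$, such that $f^*\circ s=\pi^*$ and $H^*(s)$ is a homomorphism of rings. If $k$ is algebraic over a finite field, then $W$ can be taken to be a Fermat quotient.
\end{theorem}

When $X$ is smooth, the fundamental class of $X'$ defines a trace map $\pi_*\colon R\pi_*\Lambda\to\Lambda$. The composite $\pi_*\pi^*$ is the identity of $\Lambda$, as it is so on a dense open subset. Hence:

\begin{corollary}\label{summand}
If $X$ is smooth, then $R\Gamma(\bar X,\Lambda)$ is a direct summand of $R\Gamma(\bar W,\Lambda)$, the projection being the algebraic correspondence $\pi_*f^*$. In particular, for all $j$ and $r$, the maps
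\[
H^j(\bar W,\Lambda(r))\to H^j(\bar X,\Lambda(r)),\qquad
H^j(W,\Lambda(r))\to H^j(X,\Lambda(r))
\]
defined by this correspondence are split surjective.
\end{corollary}

Over a finite field, the torsion subgroups of the groups $H^j(X,\Z_\ell(r))$ are the finite groups that enter the $\ell$-part of the formula for the special value of $Z(X,t)$ at $t=q^{-r}$ (\cite{MR}, \S 4). They too come from Fermat curves.

\begin{corollary}\label{torsion}
Let $X$ be smooth and projective over a finite field $k$ of characteristic $p$, let $r\in\Z$, and let $P$ be a finite set of primes different from $p$. There exist a Fermat quotient $W$ over $k$ and maps $\pi,f$ as above such that
\[
\pi_*f^*\colon H^j(W,\Z_\ell(r))_{\mathrm{tors}}\longrightarrow H^j(X,\Z_\ell(r))_{\mathrm{tors}}
\]
is surjective for all $\ell\ne p$ when $j\neq 2r+1$, and for all $\ell\in P$ when $j=2r+1$.
\end{corollary}

In \S 6 we show also that $H^*(\bar X,\Z_\ell)$ is a direct summand of the completed cohomology of one tower of such quotients, and that Galois \'etale covers of degree invertible in $k$ are pulled back from the same tower.

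\subsection{Examples}

\begin{plain}
Let $X$ be a smooth projective surface over a finite field. By the Kummer sequence and Corollary \ref{summand}, every element of $\Br(X)$ of order prime to $p$ is obtained by a rational map from a class in $H^2(W,\mathbb{G}_m)$, with $W$ a Fermat quotient over the same field. No finiteness of $\Br(X)$ is assumed.
\end{plain}

\begin{plain}
Let $X\subset\mathbb{P}^3_{\mathbb{C}}$ be a very general surface of large degree. For every rational map from $X$ to a product-quotient, the pullback of $H^2(W,\Q)$ has zero primitive component. Nevertheless, for each $n$ there is such a map giving all of $H^2(X,\Z/n\Z)$.
\end{plain}

\subsection{Outline of the proof}

Let $G$ be the absolute Galois group of $F=k(X)$. A function $x\in F^{\sep}$, together with $N$th roots of $x$ and $x-1$, is a point of a Fermat curve. Using many functions at once, we get products of curves $V_i$ on which $G$ acts, and equivariant rational maps $X_i\dashrightarrow V_i$ from finite Galois covers $X_i$ of $X$ (\S 3). Consider
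\[
X\longleftarrow (V_i\times X_i)/G\longrightarrow V_i/G=W_i .
\]
In the limit over $i$, the fibres of the second map are quotients of the absolute integral closure of $X$ by the stabilizers of points. We prove that the Sylow $\ell$-subgroups of these stabilizers lie in inertia groups of valuations (\S 4), and that the quotient by any group with this property is acyclic (\S 2). A class pulled back from $X$ therefore descends to some $W_i$ (\S 5).

\subsection{Notes}

\begin{plain}
Theorem \ref{main} falls short of (A). It proves neither the Tate conjecture nor the conjecture of \cite{MR}. The variety $W$ depends on $n$ and is usually singular, the section $s$ is not claimed to be algebraic, and the classes $s(\alpha)$ need not lift to $\Z_\ell$-cohomology.
\end{plain}

\begin{plain}
The closest earlier result is that of \cite{BT}. We take from it, and from Bogomolov's earlier work, the idea that the stabilizers of a suitable Galois action come from valuations. The theorem of \cite{BT} concerns classes at the generic point, and rests on the norm residue theorem. Ours includes the classes that vanish on a dense open subset, has a projective target, respects products and the Galois action, and holds over every perfect field. Its proof uses neither the norm residue theorem nor any form of resolution of singularities.

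The valuations are supplied by the theory of rigid elements of Ware and of Arason, Elman, and Jacob \cite{AEJ}. Lemma \ref{schmidt} adapts F.\,K. Schmidt's argument on fields with two independent henselian valuations, and Lemma \ref{smith} is a standard step in Smith theory. The use of all the Kummer data of a field to build a space was suggested by the construction of Kucharczyk and Scholze \cite{KS}.
\end{plain}

\subsection{Notations}

Varieties are geometrically integral. We write $\Gamma=\Gal(\bar k/k)$, and a bar denotes base change to $\bar k$. The integers $n,N$ and the primes $\ell$ are always invertible in $k$. A scheme is \emph{acyclic} if its \'etale cohomology with coefficients in $\Lambda$ is $\Lambda$ in degree $0$ and vanishes in positive degrees.

We use freely the proper base change and finiteness theorems. We also use that \'etale cohomology is unchanged by universal homeomorphisms, and that it commutes with filtered limits of quasi-compact separated schemes with affine transition maps.

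\section{Quotients of the absolute integral closure}

In this section, $Z_0$ is a projective variety over $\bar k$ with function field $E$, and $Z$ is its normalization in an algebraic closure $\Omega$ of $E$. For a closed subgroup $H$ of $\Aut(\Omega/E)$, the quotient $Z/H$ is the normalization of $Z_0$ in $\Omega^H$. Its geometric points are the $H$-orbits of geometric points of $Z$.

\subsection{Three lemmas}

The first lemma is well known (cf.\ \cite{Artin}).

\begin{lemma}\label{aic}
The scheme $Z$ is acyclic. Let $c\in Z$ have image $c_0\in Z_0$. Then $\kappa(c)$ is an algebraic closure of $\kappa(c_0)$, and the closure $Z_c$ of $c$ is the normalization of $\overline{\{c_0\}}$ in $\kappa(c)$.
\end{lemma}

\begin{proof}
The affine rings of $Z$ are domains over which every monic polynomial splits into linear factors. This property passes to localizations and to quotients by prime ideals. A domain having it is normal with algebraically closed fraction field, which gives the assertions about $c$. A local ring having it is strictly henselian, and so the \'etale cohomology of $Z$ equals its Zariski cohomology. Finally, a constant sheaf on an irreducible space is flasque.
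\end{proof}

Every valuation ring of $\Omega$ containing $\bar k$ has a unique centre on $Z$, because $Z_0$ is proper and valuation rings are integrally closed.

\begin{lemma}\label{schmidt}
Let $H$ be a closed pro-$\ell$ subgroup of $\Aut(\Omega/E)$ that stabilizes a valuation ring $\cO_1\supset\bar k$ of $\Omega$ of rank one, with centre $c$. Then $H$ acts freely on the geometric points of $Z\smallsetminus Z_c$.
\end{lemma}

\begin{proof}
Suppose that $h\in H$ fixes a point $y\notin Z_c$ and acts trivially on $\kappa(y)$. Let $K=\Omega^h$. It is a perfect field containing $\mu_\ell$ whose absolute Galois group is pro-$\ell$. To prove that $h=1$, it suffices by Kummer theory to show that every element of $K$ is an $\ell$th power in $K$.

Choose an affine open subset of $Z_0$ containing the images of $y$ and $c$, and let $\Spec R$ be its inverse image in $Z$. The primes $\mathfrak{p}_y$ and $\mathfrak{p}_c$ of $R$ are stable under $h$, and $\mathfrak{p}_c\not\subset\mathfrak{p}_y$. Multiplying together the finitely many $h$-conjugates of an element of $\mathfrak{p}_c\smallsetminus\mathfrak{p}_y$, we find an $a\in R\cap K$ lying in $\mathfrak{p}_c$ but not in $\mathfrak{p}_y$. In particular, $a$ lies in the maximal ideal $\m_1$ of $\cO_1$.

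Let $0\ne b\in R\cap K$. Put $u=b$ if $b\notin\mathfrak{p}_y$, and $u=b+a^M$ otherwise. As $\cO_1$ has rank one, for large $M$ we have
\[
u\in (R\cap K)\smallsetminus\mathfrak{p}_y,\qquad u/b\in 1+\m_1 .
\]
If $\alpha^\ell=u$, then $\alpha\in R\smallsetminus\mathfrak{p}_y$, and $h\alpha/\alpha$ is an $\ell$th root of unity congruent to $1$ modulo $\mathfrak{p}_y$. Thus $\alpha\in K$. The element $u/b$ has exactly one $\ell$th root in $1+\m_1$, and this root is also fixed by $h$. Therefore $b$ is an $\ell$th power in $K$. This completes the proof because $K$ is the fraction field of $R\cap K$.
\end{proof}

\begin{lemma}\label{smith}
Let $H$ be a closed subgroup of $\Aut(\Omega/E)$ that fixes a point $c$ and acts freely on the geometric points of $Z\smallsetminus Z_c$. Then $H^*(Z/H,\Lambda)\to H^*(Z_c/H,\Lambda)$ is an isomorphism.
\end{lemma}

\begin{proof}
On $Z$ and on each of its quotients, let $\Lambda_!$ denote the extension by zero of $\Lambda$ from the complement of the image of $Z_c$. Lemma \ref{aic} shows that $Z$ and $Z_c$ are both acyclic, and so $H^*(Z,\Lambda_!)=0$.

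Let $U$ be an open normal subgroup of $H$, and let $\rho\colon Z/U\to Z/H$ be the quotient map, which is integral. Each stalk of $\rho_*\Lambda_!$ is either zero or the regular representation of $H/U$. Hence the derived invariants of $H/U$ on $\rho_*\Lambda_!$ reduce to $\Lambda_!$ in degree $0$, and there is a spectral sequence
\[
H^a\bigl(H/U,H^b(Z/U,\Lambda_!)\bigr)\Longrightarrow H^{a+b}(Z/H,\Lambda_!).
\]
In the limit over $U$, its initial terms become $H^a(H,H^b(Z,\Lambda_!))=0$. Thus $H^*(Z/H,\Lambda_!)=0$. The map from $Z_c/H$ onto its image in $Z/H$ is a universal homeomorphism, and the lemma follows.
\end{proof}

\subsection{Inertial subgroups}

\begin{definition}
A closed subgroup $H$ of $\Aut(\Omega/E)$ is \emph{inertial} if it stabilizes some valuation ring $\cO\supset\bar k$ of $\Omega$ and acts trivially on the residue field of $\cO$.
\end{definition}

\begin{proposition}\label{acyclic}
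Let $H$ be a closed subgroup of $\Aut(\Omega/E)$. If the Sylow $\ell$-subgroups of $H$ are inertial for all $\ell\mid n$, then $Z/H$ is acyclic.
\end{proposition}

\begin{proof}
We may suppose that $n$ is a power of $\ell$. Let $P$ be a Sylow $\ell$-subgroup of $H$, and let $U$ and $\rho$ be as in the last proof. The direct image of $\Lambda$ under $Z/PU\to Z/H$ is $(\rho_*\Lambda)^{P}$. Averaging over the set $H/PU$, whose cardinality is prime to $\ell$, retracts this sheaf onto $(\rho_*\Lambda)^H=\Lambda$. In the limit over $U$, we find that $H^*(Z/H,\Lambda)$ injects into $H^*(Z/P,\Lambda)$. We may therefore suppose that $H$ is pro-$\ell$ and inertial, say for $\cO$.

We use induction on $\dim Z_0$. If $\cO=\Omega$, then $H=1$ and Lemma \ref{aic} applies. Otherwise $\cO$ has finite nonzero rank, and so has a unique prime $\m_1$ of height one. The localization $\cO_1$ of $\cO$ at $\m_1$ is an $H$-stable valuation ring of rank one. Its centre $c$ is fixed by $H$ and is not the generic point. By Lemmas \ref{schmidt} and \ref{smith}, it suffices to show that $Z_c/H$ is acyclic.

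Inside the field $\cO_1/\m_1$, the intersection $\kappa(c)\cap(\cO/\m_1)$ is an $H$-stable valuation ring of $\kappa(c)$ containing $\bar k$. Its residue field embeds equivariantly in that of $\cO$. Therefore the image of $H$ in $\Aut(\kappa(c)/\kappa(c_0))$ is inertial. By Lemma \ref{aic}, the induction hypothesis applies to $Z_c$.
\end{proof}

\section{Twisted products of curves}

In proving Theorem \ref{main}, we may replace $X$ with its normalization and suppose that $d=\dim X\geq1$. Let $F=k(X)$, and let $\Omega\supset F^{\sep}\supset\bar k$ be algebraic and separable closures of $F$. Put
\[
G=\Gal(F^{\sep}/F),\qquad \bar G=\Gal(F^{\sep}/F\bar k)=\Aut(\Omega/F\bar k).
\]
Let $X^+$ be the normalization of $\bar X$ in $\Omega$.

\subsection{The curves}

Let $B$ be a finite $\Gamma$-stable subset of $\bar k$ containing $0$ and $1$. In the projective space with coordinates $z$ and $y_b$ ($b\in B$), let $C(N,B)$ be the smooth curve
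\[
y_b^N=y_0^N-bz^N\qquad(b\in B\smallsetminus\{0\}).
\]
The function $\xi=(y_0/z)^N$ realizes it as the Kummer cover of $\mathbb{P}^1$ obtained by extracting $N$th roots of the functions $\xi-b$. The Galois group of this cover is $A=\mu_N^B$, acting on the coordinates $y_b$. For $B=\{0,1\}$, we get the Fermat curve of degree $N$. The group $\Gamma$ acts semilinearly on $C(N,B)$, permuting the $y_b$ as it permutes $B$.

At most one coordinate vanishes at any geometric point of $C(N,B)$. Therefore the stabilizer of the point in $A$ is
\begin{equation}\label{stab}
\begin{cases}
\text{the $b$th factor of }\mu_N^B&\text{if }y_b=0,\\
\text{the diagonal of }\mu_N^B&\text{if }z=0,\\
\text{trivial}&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{The tower}

Let $I$ be the set of triples $i=(N,B,S)$, with $N$ and $B$ as above and $S$ a nonempty finite $G$-stable subset of $F^{\sep}\smallsetminus\bar k$. \emph{When $k$ is algebraic over a finite field, we allow only $B=\{0,1\}$.} The set $I$ is directed by divisibility of $N$ and inclusion of $B$ and $S$. It does not depend on $n$.

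For $i=(N,B,S)$, put $C_i=C(N,B)$, $A_i=\mu_N^B$, and
\[
\Sigma_i=\{\sigma\in C_i(F^{\sep})\mid \xi(\sigma)\in S\}.
\]
This is a finite free $A_i$-set with $\Sigma_i/A_i=S$, and $G$ acts compatibly on $A_i$ and $\Sigma_i$. Let $F_i$ be the finite Galois extension of $F$ generated by $B$, $\mu_N$, and the affine coordinates of the points of $\Sigma_i$. The union of the fields $F_i$ is $F^{\sep}$. Put
\[
k_i=F_i\cap\bar k,\qquad G_i=\Gal(F_i/F),\qquad \Delta_i=\Gal(F_i/Fk_i).
\]
Then $\Delta_i$ is the image of $\bar G$ in $G_i$. Let $X_i$ be the normalization of $X$ in $F_i$. It is a variety over $k_i$, and $X_i/G_i=X$.

Define a variety over $k_i$ by
\[
V_i=\bigl\{(w_\sigma)\in C_i^{\Sigma_i}\bigm| w_{a\sigma}=a\,w_\sigma\text{ for all }a\in A_i,\ \sigma\in\Sigma_i\bigr\}.
\]
A choice of representatives for $\Sigma_i/A_i$ identifies $V_i$ with $C_i^{|S|}$. The group $G_i$ acts semilinearly on $V_i$ through its actions on $C_i$ and $\Sigma_i$. The subgroup $\Delta_i$ acts simply by permuting the indices $\sigma$, and hence through $A_i^{|S|}\rtimes S_{|S|}$. The tautological $F_i$-point $w_\sigma=\sigma$ defines a $G_i$-equivariant rational map
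\[
t_i\colon X_i\dashrightarrow V_i .
\]

We now form the following projective varieties over $k$, with their projections:
\[
X\xleftarrow{\ p_i\ }Y_i=(V_i\times_{k_i}X_i)/G_i\xrightarrow{\ q_i\ }W_i=V_i/G_i .
\]
Writing $\bar V_i$ and $\bar X_i$ for the base changes from $k_i$ to $\bar k$, we have $\bar W_i=\bar V_i/\Delta_i$ and $\bar Y_i=(\bar V_i\times\bar X_i)/\Delta_i$. Thus $W_i$ is a product-quotient, and it is a Fermat quotient when $k$ is algebraic over a finite field.

Let $X_i'$ be the normalization of the quotient by $G_i$ of the closure of the graph of $t_i$. It has function field $F$ and a morphism $\iota_i\colon X_i'\to Y_i$. We put
\begin{equation}\label{maps}
\pi_i=p_i\iota_i\colon X_i'\to X,\qquad f_i=q_i\iota_i\colon X_i'\to W_i .
\end{equation}
The morphism $\pi_i$ is birational.

Let $i=(N,B,S)\leq j=(N',B',S')$. Forgetting the extra coordinates and raising the others to the power $N'/N$ gives a map $C_j\to C_i$, equivariant for a surjection $A_j\to A_i$. Each $\sigma\in\Sigma_i$ lifts to some $\sigma'\in\Sigma_j$, unique up to the kernel of this surjection. We obtain a morphism $V_j\to V_i$ by taking $w_\sigma$ to be the image of $w_{\sigma'}$. It is compatible with the actions of $G$ and with the tautological points. All the above varieties and maps therefore form inverse systems indexed by $I$.

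\section{Stabilizers and valuations}

A \emph{point of the tower} is a compatible family $w=(w_i)_{i\in I}$ with $w_i\in\bar V_i(L)$, where $L$ is an algebraically closed extension of $\bar k$. The stabilizers $H_i\subset\bar G$ of the $w_i$ form a decreasing family of open subgroups. We put $H_w=\bigcap_i H_i$.

\begin{proposition}\label{inertial}
For every point $w$ of the tower, every closed pro-$\ell$ subgroup $H$ of $H_w$ is inertial.
\end{proposition}

We shall use the following special case of the rigid element theorem.

\begin{theorem}[\cite{AEJ}, Theorem 2.16]\label{rigid}
Let $K$ be a field, and let $T$ be a subgroup of $K^\times$ containing $-1$. Suppose that $1+x\in T\cup xT$ for all $x\in K^\times\smallsetminus T$. Then there exist a valuation ring $\cO$ of $K$ and a subgroup $T'\supset T$ of $K^\times$ such that $(T':T)\leq2$ and $\cO^\times\subset T'$.
\end{theorem}

For the rest of this section, $H$ is as in Proposition \ref{inertial}, and
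\[
K=(F^{\sep})^H,\qquad T=\bigcap\nolimits_{e\geq 1}K^{\times\ell^e}.
\]
Note that $\bar k^\times\subset T$.

\begin{lemma}\label{alt}
Let $x\in K^\times\smallsetminus T$, and let $B$ be one of the sets allowed in the definition of $I$. Either $x-b\in T$ for all $b\in B\smallsetminus\{0\}$, or $x-b\in xT$ for all $b\in B$.
\end{lemma}

\begin{proof}
Let $N=\ell^e$ be so large that $x\notin K^{\times N}$. As $x\notin\bar k$, the triple $i=(N,B,Gx)$ belongs to $I$. Choose $\sigma\in\Sigma_i$ with $\xi(\sigma)=x$. For $h\in H$, we have $h\sigma=\chi(h)\sigma$, where the $b$th component $\chi_b$ of $\chi\colon H\to\mu_N^B$ is the Kummer character of $x-b$. Because $h$ fixes $w_i=(w_\sigma)$,
\[
w_\sigma=w_{h\sigma}=\chi(h)\,w_\sigma .
\]
Now $\chi_0\neq1$, and so (\ref{stab}) shows that $\chi(H)$ lies either in the factor indexed by $0$ or in the diagonal. In the first case, $x-b\in K^{\times N}$ for all $b\ne0$. In the second, $(x-b)/x\in K^{\times N}$ for all $b$. One of the two cases occurs for infinitely many $e$.
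\end{proof}

\begin{lemma}\label{units}
There is a valuation ring $\cO$ of $K$ with $\bar k\subset\cO$ and $\cO^\times\subset T$.
\end{lemma}

\begin{proof}
The group $K^\times/T$ is torsion-free. Indeed, it has no torsion prime to $\ell$ because the groups $K^\times/K^{\times\ell^e}$ have none. If $x^\ell=y^{\ell^{e+1}}$, then $x\in\mu_\ell\,y^{\ell^e}\subset K^{\times\ell^e}$, and so it has no $\ell$-torsion either.

Lemma \ref{alt}, applied to $-x$ and $B=\{0,1\}$, verifies the hypothesis of Theorem \ref{rigid}. Necessarily $T'=T$, and so we obtain a valuation $v$ of $K$ with $\cO_v^\times\subset T$. If $k$ is algebraic over a finite field, then $\bar k^\times$ is torsion, $v$ is trivial on it, and we take $\cO=\cO_v$.

For any other $k$, we take the coarsening
\[
\cO=\{x\in K\mid v(x)\geq v(c)\text{ for some }c\in\bar k^\times\},
\]
which contains $\bar k$. Suppose that $x\in\cO^\times\smallsetminus T$. Then $v(c')\leq v(x)\leq v(c)$ for some $c,c'\in\bar k^\times$. Both inequalities are strict, since $\bar k^\times\cO_v^\times\subset T$. Hence
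\[
x-c\in x\,\cO_v^\times\subset xT,\qquad x-c'\in c'\cO_v^\times\subset T .
\]
This contradicts Lemma \ref{alt} for any $B$ containing $c$ and $c'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inertial}]
Extend the valuation of Lemma \ref{units} to $\Omega$, and let $H_0\subset H$ be its inertia group over $K$. Suppose that $H_0\neq H$. As $H$ is pro-$\ell$, the subgroup $H_0$ is contained in an open normal subgroup of index $\ell$. The inertia field therefore contains $x^{1/\ell}$ for some $x\in K^\times\smallsetminus K^{\times\ell}$. But the inertia field has the same value group as $K$, and so
\[
x\in\cO^\times K^{\times\ell}\subset TK^{\times\ell}=K^{\times\ell}.
\]
This contradiction shows that $H=H_0$.
\end{proof}

\section{Proof of the theorem}

\subsection{The fibres of $q_i$}

Let $w_i\in\bar V_i(L)$ be a geometric point with stabilizer $H_i$. The natural map from $(\bar X_i/H_i)_L$ to the fibre of $q_i$ at the image of $w_i$ is finite and bijective on geometric points, and so is a universal homeomorphism. By proper base change,
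\begin{equation}\label{stalk}
(R^bq_{i*}\Lambda)_{w_i}\simeq H^b(\bar X_i/H_i,\Lambda),
\end{equation}
compatibly with the transition maps. In particular, $q_{i*}\Lambda=\Lambda$, and $R^bq_{i*}\Lambda=0$ for $b>2d$. We write $u$ for any of the transition maps $W_j\to W_i$.

\begin{lemma}\label{kill}
For each $i\in I$, there is a $j\geq i$ such that $u^*R^bq_{i*}\Lambda\to R^bq_{j*}\Lambda$ is zero for all $b\geq1$.
\end{lemma}

\begin{proof}
For $j\geq i$, let $E_j\subset\bar V_j$ be the set of points at which one of these maps is nonzero on the stalk. It is constructible, because the image of a morphism of constructible sheaves is constructible. The transition maps send $E_{j'}$ into $E_j$. In the constructible topology, the $E_j$ thus form an inverse system of compact Hausdorff spaces.

Suppose that none of them is empty. Then their inverse limit has a point. On taking $L$ to be an algebraic closure of the union of the residue fields of its components, we obtain a point $w$ of the tower with $w_j$ lying over $E_j$ for all $j\geq i$.

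The scheme $\varprojlim_j\bar X_j/H_j$ is the normalization of $\bar X$ in $(F^{\sep})^{H_w}$, and $X^+/H_w$ maps to it by a universal homeomorphism. Propositions \ref{inertial} and \ref{acyclic} give
\[
\varinjlim\nolimits_j H^b(\bar X_j/H_j,\Lambda)=H^b(X^+/H_w,\Lambda)=0\qquad(b\geq1).
\]
The finite group $\bigoplus_{b\geq1}H^b(\bar X_i/H_i,\Lambda)$ therefore maps to zero at some level $j$. By (\ref{stalk}), this contradicts the fact that $w_j$ lies over $E_j$.
\end{proof}

\subsection{Descent along $q_i$}

\begin{proposition}\label{descent}
For each $i\in I$, there exist $j\geq i$ and a morphism
\[
\lambda\colon R\Gamma(\bar Y_i,\Lambda)\to R\Gamma(\bar W_j,\Lambda)
\]
in $\mathsf{D}^b_c(k,\Lambda)$ such that $q_j^*\circ\lambda$ and $\lambda\circ q_i^*$ are the transition maps.
\end{proposition}

\begin{proof}
On $W_i$ we have a distinguished triangle
\[
\Lambda\to Rq_{i*}\Lambda\to\cK_i\to\Lambda[1],\qquad \cK_i=\tau_{\geq1}Rq_{i*}\Lambda,
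\]
and $\cK_i$ is concentrated in degrees $1,\ldots,2d$. Choose $i=i_0\leq i_1\leq\cdots\leq i_{2d}=j$ with each step as in Lemma \ref{kill}.

If a complex $P$ is concentrated in degrees $\leq e$, then any morphism $P\to Q$ that is zero on the cohomology sheaves of degree $e$ factors through $\tau_{\leq e-1}Q$. It follows by induction on $a$ that $u^*\cK_i\to\cK_{i_a}$ factors through $\tau_{\leq 2d-a}\cK_{i_a}$. For $a=2d$, this says that $u^*\cK_i\to\cK_j$ is zero.

Consequently $u^*Rq_{i*}\Lambda\to Rq_{j*}\Lambda$ factors through a morphism $\phi\colon u^*Rq_{i*}\Lambda\to\Lambda$. On the cohomology sheaves of degree $0$, the morphism $\phi$ is the identity of $\Lambda$. The composite
\[
R\Gamma(\bar W_i,Rq_{i*}\Lambda)\longrightarrow R\Gamma(\bar W_j,u^*Rq_{i*}\Lambda)\xrightarrow{\ \phi\ }R\Gamma(\bar W_j,\Lambda)
\]
is the required $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
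Choose any $i$, take $j$ and $\lambda$ as in Proposition \ref{descent}, and put $s=\lambda\circ p_i^*$. Then $q_j^*s=p_j^*$. By (\ref{maps}),
\[
f_j^*s=\iota_j^*q_j^*s=\iota_j^*p_j^*=\pi_j^* .
\]
These identities persist when $j$ is increased and $s$ is composed with the transition map.

As $p_j^*$ and $q_j^*$ are homomorphisms of rings, the classes $s(1)-1$ and $s(\alpha\beta)-s(\alpha)s(\beta)$ lie in the kernel of $q_j^*$. Proposition \ref{descent}, applied to $j$, shows that this kernel is killed by some transition map. After increasing $j$, we may therefore suppose that $H^*(s)$ is a homomorphism of rings. We take $W=W_j$, $X'=X_j'$, $\pi=\pi_j$, and $f=f_j$.
\end{proof}

\section{Applications}

\subsection{The finite groups in the special value formula}

\begin{proof}[Proof of Corollary \ref{torsion}]
Consider the exact sequences
\[
0\to H^{j-1}(\bar X,\Z_\ell(r))_\Gamma\to H^j(X,\Z_\ell(r))\to H^j(\bar X,\Z_\ell(r))^\Gamma\to0 .
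\]
For almost all $\ell$, the groups $H^*(\bar X,\Z_\ell)$ are torsion-free \cite{Gabber}. When $j-1\neq2r$, the determinant of $1-\mathrm{Frob}$ on $H^{j-1}(\bar X,\Q_\ell(r))$ is a nonzero rational number independent of $\ell$ \cite{D74}. For $j\neq2r+1$, the middle group is therefore torsion-free for almost all $\ell$. It follows that a single integer $n$ prime to $p$ kills all the groups $H^j(X,\Z_\ell(r))_{\mathrm{tors}}$ in question. Apply Theorem \ref{main} with this $n$.

Let $\ell^a$ be the $\ell$-part of $n$. Each class $\beta$ in one of these groups is the Bockstein $\delta\alpha$ of some $\alpha\in H^{j-1}(X,\Z/\ell^a(r))$. The class $\delta(s\alpha)\in H^j(W,\Z_\ell(r))$ is torsion, and
\[
\pi_*f^*\delta(s\alpha)=\pi_*\delta(\pi^*\alpha)=\pi_*\pi^*\beta=\beta.\qedhere
\]
\end{proof}

\subsection{Completed cohomology}

\begin{corollary}
Let $X$ be smooth and projective. For every $\ell$, the $\Gamma$-module $H^*(\bar X,\Z_\ell)$ is canonically a direct summand of
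\[
\varprojlim_a\ \varinjlim_{i\in I}\ H^*(\bar W_i,\Z/\ell^a).
\]
\end{corollary}

\begin{proof}
By Proposition \ref{descent}, the maps $q_i^*$ induce an isomorphism
\[
q^*\colon\varinjlim H^*(\bar W_i,\Z/\ell^a)\to\varinjlim H^*(\bar Y_i,\Z/\ell^a).
\]
By the projection formula, the maps $\pi_{i*}f_i^*$ are compatible as $i$ varies. They give a left inverse to $(q^*)^{-1}p^*$. All these maps are $\Gamma$-equivariant and natural in the coefficients, and so we may pass to the limit over $a$.
\end{proof}

Over a finite field, then, every zero and pole of $Z(X,t)$ is accounted for by Frobenius acting on the completed cohomology of a tower of Fermat quotients.

\subsection{\'Etale covers}

\begin{corollary}
Let $X$ be normal and projective. Let $\tilde X\to\bar X$ be a connected Galois \'etale cover whose group $Q$ has order invertible in $k$. For some $i$, there is an \'etale $Q$-cover of $\bar W_i$ whose pullback by $f_i$ is isomorphic to $\pi_i^*\tilde X$.
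\end{corollary}

\begin{proof}
Let $\rho\colon\bar G\to Q$ define the cover, and consider only those $i$ for which $\rho$ factors through $\Delta_i$. An inertial subgroup of $\bar G$ fixes a geometric point of $X^+$, namely one lying over the centre of the valuation, and so it is killed by $\rho$. By Proposition \ref{inertial}, $\rho(H_w)=1$ for every point $w$ of the tower. As $\Ker\rho$ is open, $\rho(H_i)=1$ for all sufficiently large $i$ (depending on $w$).

The points of $\bar V_i$ whose geometric stabilizer is not contained in $\Ker\rho$ form a closed subset. The compactness argument of Lemma \ref{kill} shows that this subset is empty for some $i$. Then $\bar V_i/\Ker\rho\to\bar W_i$ is an \'etale $Q$-cover. The map $t_i$ identifies its pullback with $\pi_i^*\tilde X$ at the generic point, and hence everywhere, since $X_i'$ is normal.
\end{proof}

\subsection{Fermat curves over other fields}

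The hypothesis on $k$ in the last sentence of Theorem \ref{main} cannot be omitted. Let $k$ be algebraically closed of characteristic $p>2$, and let $c\in k$ be transcendental over $\F_p$. Let $X$ be the elliptic curve $y^2=x(x-1)(x-c)$, and let $\alpha\in H^1(X,\Z/2\Z)$ be the class of the \'etale cover obtained by adjoining $\sqrt x$.

Choose a valuation $v$ of $k$ with $v(c)>0$. Extend it to $k(x)$, with value group $v(k^\times)\oplus\Z\,v(x)$, by making $v(x)$ positive and infinitesimal. Then
\[
x(x-1)(x-c)=-x^2(1-x)(1-c/x)
\]
is a square in the henselization. Hence $v$ extends to $k(X)$ with the same value group, and $\alpha$ is ramified at $v$.

On the other hand, a Fermat quotient over $k$ is the base change of a projective variety $W_0$ over $\bar\F_p$, and its \'etale double covers come from $W_0$. Every point $\Spec k(X)\to W_0$ extends to the valuation ring of $v$. The pullbacks of these covers are therefore unramified at $v$, and none of them is $\alpha$.

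\subsubsection*{Final note}

Let $X$ be smooth and projective over a finite field. Suppose that, for one prime $\ell$ and one product-quotient $W$, the group $H^*(\bar X,\Z/\ell\Z)$ is spanned by images of classes in $H^*(\bar W,\Z_\ell)$. Then Nakayama's lemma gives (A) for $X$. The gap between Theorem \ref{main} and this statement is the torsion in the cohomology of $W$. Fermat quotients cannot close it in general, because each of their Frobenius eigenvalues has a power lying in a cyclotomic field.

\end{document}
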